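\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\hi}{\mathrm{hi}}
\newcommand{\gap}{\mathrm{gap}}

\title{Deterministic Sparse Walsh--Hadamard Transform\\ in Time Linear in the Sparsity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic, non-adaptive algorithm that computes a $k$-sparse approximation to the Walsh--Hadamard transform of a signal of length $N$ in time $k\eps^{-2}(\log N)^{O(1)}$. Its $\ell_1$ error is at most $1+\eps$ times the optimum. The best previous algorithm, by Cheraghchi and Indyk, takes time $k^{1+\alpha}(\log N)^{2/\alpha+O(1)}$ for fixed $\alpha>0$ and gives a constant-factor approximation. We also obtain the stronger $\ell_2/\ell_1$ guarantee from $k(\log N)^{O(1)}$ explicit queries, in time $k^{3/2}(\log N)^{O(1)}$.

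The main tool is an explicit family of $n^{O(1)}$ linear maps $\F_2^n\to\F_2^r$ such that every set of size $2^r$ has an image of size at least $2^r/n^{O(1)}$ under one of them.
\end{abstract}

\section{Introduction}

Let $n\ge2$ and $N=2^n$. We have query access to $f:\F_2^n\to\mathbb Z$ with $|f|\le2^\beta$, for a known integer $\beta\ge0$. We want to approximate its Walsh--Hadamard transform
\[
x(u)=\sum_{\xi\in\F_2^n}(-1)^{\langle u,\xi\rangle}f(\xi).
\]
All guarantees below are scale invariant, so this covers fixed-point inputs and any normalization. Let $H_kx$ keep $k$ entries of $x$ of largest magnitude and set the others to zero. Put $\sigma_k(x)=\|x-H_kx\|_1$. Time means bit operations on a random-access machine, and sparse vectors are stored as lists. We write $\log$ for the logarithm to base $2$.

\subsection{Previous results}

Cheraghchi and Indyk \cite{CI} proved the following for every fixed $\alpha>0$ and $\beta=n^{O(1)}$. A deterministic non-adaptive algorithm finds a $k$-sparse $\tilde x$ with $\|x-\tilde x\|_1=O(\sigma_k(x))$ in time
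\[
k^{1+\alpha}n^{2/\alpha+O(1)}.
\]
They identified $k\,n^{O(1)}$ as the goal and showed that it would follow from nearly optimal explicit linear lossless condensers. To my knowledge such condensers are still unknown, and the theorem has not been improved. It is the deterministic bound listed for the Boolean cube in the recent comparison of Cheraghchi and Lyu \cite[Table~1]{CL}.

Linear dependence on $k$ is known for randomized algorithms \cite{CI,AZKK}. Other deterministic sparse Fourier algorithms are at least quadratic in $k$. These include the algorithms of Iwen \cite{Iwen} and of Li and Nakos \cite{LN} for cyclic groups, and the adaptive algorithm of Bringmann et al.\ \cite{BKM} for exactly sparse spectra.

The stronger $\ell_2/\ell_1$ guarantee is $\|x-\tilde x\|_2=O(\sigma_k(x)/\sqrt k)$. It is usually derived from the restricted isometry property (RIP). A random set of $k\,n^{O(1)}$ Hadamard rows has the RIP \cite{HR}, but explicit constructions based on coherence need about $k^2$ rows. For unrestricted matrices, in certain ranges of $N$, this was improved slightly by Bourgain et al.\ \cite{BDFKK}, and recently to $k^{3/2+o(1)}$ by K\"ummerle and Mixon \cite{KM}.

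\subsection{New results}

\begin{theorem}\label{thm:main}
Let $1\le k\le N$ and $0<\eps\le1$. There are deterministic algorithms, using non-adaptive queries to $f$, with the following guarantees.
\begin{enumerate}
\item[(a)] With $k\eps^{-2}n^{O(1)}$ queries and time $k\eps^{-2}(n+\beta)^{O(1)}$, one finds a $k$-sparse $\tilde x$ with
\[\|x-\tilde x\|_1\le(1+\eps)\,\sigma_k(x).\]
\item[(b)] With $k\,n^{O(1)}$ queries and time $k(n+\beta)^{O(1)}$, one finds a $k$-sparse $\tilde x$ with
\[\|x-\tilde x\|_2\le\|x\|_1/\sqrt k.\]
\item[(c)] With $k\,n^{O(1)}$ queries and time $k^{3/2}(n+\beta)^{O(1)}$, one finds a $2k$-sparse $\tilde x$ with
\[\|x-\tilde x\|_2\le\sigma_k(x)/\sqrt k.\]
\end{enumerate}
All implied constants are absolute. The time includes the construction of the query set.
\end{theorem}

Part (a) removes $\alpha$ from the theorem of \cite{CI} and improves its approximation factor to $1+\eps$. Linear dependence on $k$ is optimal. Indeed, the indicators of the cosets of a subspace of codimension $\lfloor\log k\rfloor$ have $k$-sparse transforms, and distinguishing all of them from $0$ takes more than $k/2$ queries.

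We do not construct lossless condensers. We show that the following weaker object suffices, and we construct it.

\begin{theorem}\label{thm:hash}
There is an absolute integer $C\ge1$ such that, for $0\le r\le n$, one can compute in time $n^{O(1)}$ a family $\cH_r$ of at most $n^C$ linear maps $\F_2^n\to\F_2^r$ with the following property. For every $S\subseteq\F_2^n$ with $|S|\ge2^r$, some $h\in\cH_r$ has $|h(S)|\ge2^r/n^C$.
\end{theorem}

Without linearity, such families follow from the dispersers of Ta-Shma, Umans and Zuckerman \cite{TUZ}. Linearity is what allows a hash function to be simulated by queries to $f$.

\begin{corollary}\label{cor:section}
For $0<\eta<1$ there is an explicit set of at least $(1-\eta)N$ Walsh functions whose real span satisfies
\[
\|x\|_1\le\sqrt N\,\|x\|_2\le\eta^{-1/2}(\log N)^{O(1)}\|x\|_1 .
\]
\end{corollary}

For constant $\eta$, the best explicit distortion I know of for subspaces of this dimension is $(\log N)^{O(\log\log\log N)}$, due to Guruswami, Lee and Razborov \cite{GLR}.

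The exponents of $n$ in our results are very large, and we make no claim of practicality. We do not construct RIP matrices. We leave open whether the time in (c) can be made linear in $k$.

\subsection{Outline and sources of ideas}

Section~\ref{sec:alg} derives Theorem~\ref{thm:main} and Corollary~\ref{cor:section} from Theorem~\ref{thm:hash}. We run a quadratic-cost estimator inside each bucket of each hash function and accept only a few estimates per bucket. A bad hash function then does almost no harm, so one moderately good function in the family is enough. Hashing by subspace queries, with bit tests, is taken from \cite{CI}. The inner estimator uses Reed--Solomon matrices as in \cite{DeVore}. Multiscale two-level hashing appears in the randomized construction of \cite{GSTV}.

Sections~\ref{sec:weak}--\ref{sec:schedule} prove Theorem~\ref{thm:hash}. Think of a set of size $2^R$ in $\F_2^{2R}$ as carrying $R$ bits of entropy, which we want to move into the first $R$ coordinates.
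\begin{itemize}
\item Section~\ref{sec:weak} gives a constant number of linear maps, one of which moves a little entropy to the left. It is a variant of the condenser of Li and Zhong \cite{LZ}, who first combined dimension expanders with the polynomial Freiman--Ruzsa theorem for this purpose.
\item Section~\ref{sec:profiles} shows that such maps can be composed with a loss of only $O(1)$ bits per parallel step. The argument is a finite version of reasoning with Kolmogorov complexity.
\item Section~\ref{sec:schedule} arranges $O(\log R)$ steps that sort the entropy. The schedule is inspired by the AKS sorting network \cite{AKS}. Its analysis uses G\"artner's exponential transform for the exclusion process \cite{Gartner}.
\end{itemize}
The only external results used in the proofs are the three stated at the start of Section~\ref{sec:weak}.

\section{The algorithms}\label{sec:alg}

In this section we assume Theorem~\ref{thm:hash} and put $P=n^C$.

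For a linear map $g:\F_2^n\to\F_2^a$, the \emph{sketch} of $e\in\R^{\F_2^n}$ is the vector $g_*e(y)=\sum_{u:g(u)=y}e(u)$, of length $2^a$. Orthogonality of characters gives
\begin{equation}\label{eq:sketch}
g_*x(y)=2^{n-a}\sum_{\xi\in\F_2^a}(-1)^{\langle\xi,y\rangle}f(g^{\mathsf T}\xi).
\end{equation}
So $g_*x$ is obtained from $2^a$ non-adaptive queries and one fast Hadamard transform of length $2^a$. If $x'$ is a known $k$-sparse vector, then $g_*(x-x')$ needs $k$ evaluations of $g$ and no further queries.

\subsection{Estimates within buckets}

A \emph{bucket} of a map $h$ is one of its fibres.

\begin{lemma}\label{lem:point}
Let $h:\F_2^n\to\F_2^r$ be linear and let $q\ge2$ be a power of two. There are $nq$ explicit linear maps, each with sketch length $2^{r+1}q$, with the following property. From the sketches of any real vector $e$ one can compute, in $2^rq^2(n+r+\log q)^{O(1)}$ operations, a vector $e_h$ with at most $2^rq^2$ nonzero entries such that
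\[
|e_h(u)-e(u)|\le\frac{3n}{q}\,\|e|_B\|_1\qquad\text{for every bucket $B$ of $h$ and every }u\in B.
\]
Each entry of $e_h$ is the sum of a (possibly empty) set of entries of $e$.
\end{lemma}

\begin{proof}
Construct $\F_q$ by exhaustive search for an irreducible polynomial. For $a\in\F_q$ let $g_a(u)=\sum_{i=1}^n u_ia^{i-1}$. This map is $\F_2$-linear, and two distinct points collide under $g_a$ for fewer than $n$ values of $a$. We use the maps $u\mapsto(h(u),g_a(u),u_i)$ for $a\in\F_q$ and $1\le i\le n$.

Fix $a$, and call the fibres of $(h,g_a)$ \emph{cells}. For each cell and each $i$ we know the sums $Y_{i,0}$ and $Y_{i,1}$ of $e$ over the parts of the cell with $u_i=0$ and $u_i=1$. The \emph{candidate} of the cell is the point whose $i$th bit is $1$ exactly when $|Y_{i,1}|>|Y_{i,0}|$. If the candidate lies in the cell, let $e^a$ take the value $Y_{1,0}+Y_{1,1}$ there. All other entries of $e^a$ are zero.

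Let $\nu_a(u)$ be the $\ell_1$ mass of $e$ on the cell of $u$, excluding $u$. We claim that
\[|e^a(u)-e(u)|\le\nu_a(u).\]
This is clear if $u$ is the candidate of its cell. If $|e(u)|>\nu_a(u)$, then for each $i$ the part containing $u$ has the strictly larger absolute sum, so $u$ is the candidate. In the remaining case $e^a(u)=0$ and $|e(u)|\le\nu_a(u)$.

For $u\in B$, the mean of $\nu_a(u)$ over $a$ is at most $(n/q)\|e|_B\|_1$. By Markov's inequality, at least two thirds of the values $e^a(u)$ meet the required error bound. Let $e_h(u)$ be their lower median. The vectors $e^a$ have at most $2^rq^2$ nonzero entries in total, so $e_h$ can be computed by sorting these entries.
\end{proof}

\subsection{Combining the estimates}

\begin{proposition}\label{prop:core}
Let $K=2^\kappa\le N$. Let $\delta_0,\dots,\delta_\kappa$ satisfy $\delta_\kappa=1$ and $\delta_r\le\delta_{r+1}\le2\delta_r$. Put $Z=\sum_{r=0}^\kappa2^r\delta_r^{-2}$.

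There is an explicit list of at most $n^{O(1)}/\delta_0$ linear maps, of total sketch length at most $Zn^{O(1)}$, with the following property. From the sketches of any real vector $e$ one can compute, in $Zn^{O(1)}$ operations, a vector $z$ such that $w=e-z$ and $E=\|e\|_1$ satisfy $\|w\|_1\le2E$ and
\begin{equation}\label{eq:levels}
\#\{u:|w(u)|>2\delta_r2^{-r}E\}\le3(2^r-1)\qquad(0\le r\le\kappa).
\end{equation}
Each entry of $z$ is the sum of a set of entries of $e$.
\end{proposition}

\begin{proof}
\emph{Algorithm.} Let $\mu_r=\delta_r/(8P^2(\kappa+1))$, and let $q_r$ be the least power of two that is at least $3n/\mu_r$. For each $r\le\kappa$ and $h\in\cH_r$, compute $e_h$ by Lemma~\ref{lem:point} with $q=q_r$. Its error at each point of a bucket $B$ is at most $\mu_r\|e|_B\|_1$.

Start with $z=0$ and run stages $r=\kappa,\kappa-1,\dots,0$. Stage $r$ has two parts.
\begin{enumerate}
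\item For each $h\in\cH_r$ and each bucket of $h$, select the $8P$ points of the bucket with the largest nonzero \emph{scores} $|e_h(u)-z(u)|$. If fewer points have a nonzero score, select all of those.
\item For each selected point $u$, set $z(u)=e_h(u)$, where $h$ is any one of the maps that selected it.
\end{enumerate}
The vector $z$ never has more than $16P^2K$ nonzero entries. Since $Z\ge K$ and $\delta_r\ge\delta_0\ge1/N$, the resource bounds follow from Lemma~\ref{lem:point} and sorting.

\emph{Analysis.} If $E=0$ then $z=0$, so assume $E>0$. Let $U_r$ be the set selected in stage $r$. Let $w_r$ be the value of $e-z$ after that stage, and let $w_{\kappa+1}=e$. Put
\[
\eta_r=\frac{\delta_r2^{-r}E}{\kappa+1},\qquad\tau_{\kappa+1}=E/K,\qquad\tau_r=\tau_{r+1}+\eta_r .
\]
Summing the errors over the selected points, the buckets and the maps gives
\begin{equation}\label{eq:damage}
\|w_r|_{U_r}\|_1\le8P^2\mu_rE=\frac{\delta_rE}{\kappa+1}=2^r\eta_r .
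\end{equation}
We show by downward induction that
\begin{equation}\label{eq:induct}
\#\{u:|w_r(u)|>\tau_r\}\le2(2^r-1).
\end{equation}
For $r=\kappa+1$ this holds because fewer than $K$ entries of $e$ exceed $E/K$ in magnitude. For the inductive step let
\[
S=\{u:|w_{r+1}(u)|>\tau_{r+1}\},\qquad W=\{u\notin U_r:|w_{r+1}(u)|>\tau_r\}.
\]
Then $|S|<4\cdot2^r$. Fix $h\in\cH_r$. Call a bucket $B$ \emph{bad} if $|B\cap S|>8P$ or $\mu_r\|e|_B\|_1>\eta_r/2$. The number of bad buckets is at most
\[
\frac{|S|}{8P}+\frac{2\mu_rE}{\eta_r}\le\frac{2^r}{2P}+\frac{2^r}{4P^2}<\frac{2^r}{P}.
\]
In any other bucket, a point with $|w_{r+1}(u)|>\tau_r$ has score greater than $\tau_{r+1}+\eta_r/2$, while every point outside $S$ has score at most $\tau_{r+1}+\eta_r/2$. Such a point is therefore selected.

Thus $W$ meets only bad buckets, and $|h(W)|<2^r/P$ for every $h\in\cH_r$. Theorem~\ref{thm:hash} gives $|W|\le2^r-1$. By \eqref{eq:damage}, at most $2^r-1$ points of $U_r$ have $|w_r(u)|>\eta_r$. Since $\tau_r\ge\eta_r$ and $w_r=w_{r+1}$ outside $U_r$, this proves \eqref{eq:induct}.

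The sequence $\delta_j2^{-j}$ is nonincreasing, so $\tau_r\le2\delta_r2^{-r}E$. The final vector $w=w_0$ agrees with $w_r$ outside $\bigcup_{j<r}U_j$. On that union, charge each point to the last stage that selected it. By \eqref{eq:damage}, the mass of $w$ there is at most $\delta_rE$. Hence at most $2^r-1$ of those entries exceed $\delta_r2^{-r}E$. Together with \eqref{eq:induct} this proves \eqref{eq:levels}.

In the same way, $w$ has mass at most $E$ on the union of all the $U_j$, and $w=e$ elsewhere. So $\|w\|_1\le2E$.
\end{proof}

We use \eqref{eq:levels} as follows. Sort the entries of $w$ by decreasing magnitude and cut off consecutive groups of sizes $3\cdot2^r$, for $r=0,\dots,\kappa-1$ (stopping if the entries run out). The entries of group $r$ have magnitude at most $2\delta_r2^{-r}E$. All remaining entries have magnitude at most $2E/K$.

\subsection{Proof of Theorem~\ref{thm:main}}

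If the value of $K$ chosen below exceeds $N$, we query all of $f$ and compute $x$ exactly, which is within the stated bounds. So assume $K\le N$.

\paragraph{Part (a).}
Let $K$ be the least power of two that is at least $48k/\eps$, and let
\[\delta_r=\max\{2^r/K,\ \eps/(144n)\}.\]
Then $2^r\delta_r^{-2}\le144nK/\eps$, so $Z\le k\eps^{-2}n^{O(1)}$. There are at most $n^{O(1)}/\eps$ maps. The grouping above gives
\begin{equation}\label{eq:head}
\|H_kw\|_1\le\frac{2kE}{K}+6\kappa\cdot\frac{\eps E}{144n}\le\frac{\eps E}{12}.
\end{equation}

Next, for any vector $y=x-w$ we have
\begin{equation}\label{eq:trunc}
\|x-H_ky\|_1\le\sigma_k(x)+3\|H_kw\|_1 .
\end{equation}
To see this, let $T$ and $T^*$ be the positions kept by $H_k$ in $y$ and in $x$. Then $\|x-H_ky\|_1=\|w|_T\|_1+\|x\|_1-\|x|_T\|_1$. Since $\|y|_T\|_1\ge\|y|_{T^*}\|_1$, we also have $\|x|_T\|_1\ge\|x|_{T^*}\|_1-\|w|_{T^*}\|_1-\|w|_T\|_1$. These two facts give \eqref{eq:trunc}.

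Compute the sketches of $x$ once, by \eqref{eq:sketch}, and set $x^0=0$. Given $x^j$, apply Proposition~\ref{prop:core} to $e=x-x^j$ and put $x^{j+1}=H_k(x^j+z)$. By \eqref{eq:head} and \eqref{eq:trunc}, the errors $E_j=\|x-x^j\|_1$ satisfy
\[E_{j+1}\le\sigma_k(x)+(\eps/4)E_j .\]
We have $E_0\le4^n2^\beta$. So for $j=n+\beta+1$,
\[E_j\le(1+\eps/3)\sigma_k(x)+\eps/4 .\]
All the vectors involved are integral. If $\sigma_k(x)=0$, then $E_j<1$ and hence $E_j=0$. Otherwise $\sigma_k(x)\ge1$, and $E_j\le(1+\eps)\sigma_k(x)$. Each iteration takes $k\eps^{-2}n^{O(1)}$ operations on integers of $O(n+\beta)$ bits.

\paragraph{Parts (b) and (c).}
Let $K$ be the least power of two that is at least $1024nk$, and let $\delta_r=\sqrt{2^r/K}$. Then $Z=(\kappa+1)K$, and there are at most $\sqrt k\,n^{O(1)}$ maps. The grouping, with $\|w\|_1\le2E$, gives
\begin{equation}\label{eq:l2}
\|w\|_2^2\le\sum_{r<\kappa}3\cdot2^r\cdot\frac{4E^2}{2^rK}+\frac{2E}{K}\cdot2E\le\frac{16nE^2}{K}\le\frac{E^2}{64k}.
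\end{equation}
We also use two elementary inequalities, valid for all vectors:
\[
\|x-H_sy\|_2\le2\|x-y\|_2+\|x-H_sx\|_2,\qquad\|v-H_kv\|_2\le\frac{\|v\|_1}{2\sqrt k}.
\]
The first follows from $\|y-H_sy\|_2\le\|y-H_sx\|_2$. The second follows from $\|v-H_kv\|_2^2\le\|H_kv\|_1\|v-H_kv\|_1/k$.

For (b), apply Proposition~\ref{prop:core} to $e=x$ and output $H_kz$. The error is at most $(\frac14+\frac12)\|x\|_1/\sqrt k$.

For (c), first run (a) with $\eps=1$ to get $x'$. Apply the proposition to $e=x-x'$, for which $E\le2\sigma_k(x)$, and output $H_{2k}(x'+z)$. By \eqref{eq:l2} and the two inequalities, with $v=x-H_kx$, the error is at most $(\frac12+\frac12)\sigma_k(x)/\sqrt k$. The queries do not depend on $x'$. Subtracting the sketches of $x'$ takes $k^{3/2}n^{O(1)}$ operations, and this is the only step that is not linear in $k$. \qed

\begin{proof}[Proof of Corollary~\ref{cor:section}]
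Let $Q$ be the query set of part (b), so $|Q|\le kn^{C'}$ for an absolute constant $C'$. Let $x$ be a real combination of the Walsh functions $u\mapsto(-1)^{\langle u,\xi\rangle}$ with $\xi\notin Q$. By \eqref{eq:sketch} all its sketches vanish, so $z=0$. Then \eqref{eq:l2} gives $\|x\|_2\le\|x\|_1/\sqrt k$. Take $k=\lfloor\eta N/n^{C'}\rfloor$. If this is zero, the whole space already satisfies the claim. The inequality $\|x\|_1\le\sqrt N\|x\|_2$ is Cauchy--Schwarz.
\end{proof}

\section{A weak linear condenser}\label{sec:weak}

The rest of the paper proves Theorem~\ref{thm:hash}. Its notation is independent of Section~\ref{sec:alg}. We use three published results.

\begin{description}
\item[Dimension expanders] (Bourgain and Yehudayoff \cite{BY}, with a reduction of Dvir and Shpilka; see \cite{DW}). There are absolute constants $d$ and $\gamma>0$ such that, for every $m$, one can compute in time $m^{O(1)}$ matrices $T_1,\dots,T_d\in\F_2^{m\times m}$ with
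$\dim\sum_iT_iV\ge(1+\gamma)\dim V$
for all subspaces $V$ of dimension at most $m/2$. (For bounded $m$ one may take all matrices.)

\item[Balog--Szemer\'edi--Gowers] (\cite[Theorem~2.29]{TV} and Ruzsa's triangle inequality). Let $K\ge2$, $M>0$, $X,Y\subseteq\F_2^m$ and $A\subseteq X\times Y$. Suppose that $|A|\ge M^2/K$ and that $X$, $Y$ and $\{x+y:(x,y)\in A\}$ have size at most $KM$. Then some $X'\subseteq X$ has $|X'|\ge K^{-O(1)}M$ and $|X'+X'|\le K^{O(1)}|X'|$.

\item[Polynomial Freiman--Ruzsa] (Gowers, Green, Manners and Tao \cite{GGMT}). If $X\subseteq\F_2^m$ is nonempty and $|X+X|\le K|X|$, then $X$ is covered by at most $2K^{12}$ cosets of a subspace of size at most $|X|$.
\end{description}

By increasing $d$, we may assume that $T_1=I$ and that the list is closed under transposition. Then, for subspaces $V',V$ with $T_iV'\subseteq V$ for all $i$,
\begin{equation}\label{eq:dim}
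\dim V-\dim V'\ge\gamma\min\{\dim V',\,m-\dim V\}.
\end{equation}
If $\dim V'\le m/2$, this follows by expanding $V'$. Otherwise $\dim V^\perp<m/2$ and $T_i^{\mathsf T}V^\perp\subseteq(V')^\perp$, and it follows by expanding $V^\perp$.

Write $z\in\F_2^{2m}$ as $(z_1,z_2)$. Consider the following $d+2$ pairs of linear maps $\F_2^{2m}\to\F_2^m$:
\begin{equation}\label{eq:pairs}
(z_1,\ z_2),\qquad(z_1,\ z_1+z_2),\qquad(z_2,\ z_1+T_iz_2)\quad(1\le i\le d).
\end{equation}
List their members, with repetitions, as $\pi_1,\dots,\pi_D$, where $D=2(d+2)$. Let $\bar t$ be the index paired with $t$. Each map $U_t=(\pi_t,\pi_{\bar t})$ is a linear bijection of $\F_2^{2m}$. For real $s$ put
\[\Delta(s)=\min\{s,\,2m-s\}.\]

\begin{lemma}\label{lem:set}
There is an absolute $c\in(0,1/4]$ such that every nonempty $A\subseteq\F_2^{2m}$, with $s=\log|A|$, satisfies
\[\max_t\log|\pi_t(A)|\ge s/2+2c\,\Delta(s)-1.\]
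\end{lemma}

\begin{proof}
Let $M=|A|^{1/2}$ and $K=2\max_t|\pi_t(A)|/M$. Since $U_t$ is injective, $K\ge2$. It suffices to show that $\Delta(s)=O(\log K)$. Write $a\gtrsim b$ for $a\ge K^{-O(1)}b$.

Delete from $A$ every pair whose first coordinate occurs in fewer than $M/(2K)$ pairs. The remaining set $A_1$ has size at least $M^2/2$. Apply Balog--Szemer\'edi--Gowers to $A_1$ and its two coordinate projections, and then apply polynomial Freiman--Ruzsa. We get a subspace $V$ with $|V|\le KM$ and a coset $x_0+V$ that contains $\gtrsim M$ first coordinates of $A_1$. So the set
\[A_2=\{(x,y)\in A_1:x\in x_0+V\}\]
has size $\gtrsim M^2$.

Let $Y'$ be the set of second coordinates that occur in at least $|A_2|/(2KM)$ pairs of $A_2$. They account for at least half of $A_2$, and each occurs in at most $KM$ pairs. Hence $|Y'|\gtrsim M$.

Fix $i$. For each $y\in Y'$, the coset $x_0+T_iy+V$ contains $\gtrsim M$ points of the image of $A$ under $z_1+T_iz_2$. This image has size at most $KM$. So $T_iY'$ meets at most $K^{O(1)}$ cosets of $V$.

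Since $d$ is constant, the linear map $y\mapsto(T_iy+V)_{i\le d}$ takes at most $K^{O(1)}$ values on $Y'$. Its kernel $V'$ therefore has size $\gtrsim M$. We have $T_iV'\subseteq V$ for all $i$, and in particular $V'\subseteq V$. So both $\dim V'$ and $\dim V$ equal $s/2\pm O(\log K)$. Now \eqref{eq:dim} gives $\min\{s/2,m-s/2\}=O(\log K)$.
\end{proof}

\section{From sets to profiles}\label{sec:profiles}

A \emph{code} on a finite set $\Omega$ is a function $L:\Omega\to[0,\infty)$ with $\sum_{w}2^{-L(w)}\le1$. At most $2^s$ points have $L\le s$. The \emph{merge} of codes $L_1,\dots,L_j$ is $L=\min_iL_i+\log j$. It is a code, and $L_i\ge L-\log j$ for each $i$.

\subsection{One block}

\begin{lemma}\label{lem:local}
There are absolute constants $\zeta\in(1/2,1)$ and $C_1\ge0$ with the following property. For every code $L$ on $\F_2^a\times\F_2^m$ there are codes $L_-$ on $\F_2^a$ and $L_+$ on $\F_2^a\times\F_2^{2m}$ such that the following holds. Suppose that $v\in\R$, $0\le s\le2m$, and
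\[L_-(y)\ge v,\qquad L_+(y,z)\ge v+s.\]
Put $\lo=\max\{0,s-m\}$ and $\hi=\min\{s,m\}$. Then there are $w_1,\dots,w_D\in[\lo,\hi]$ with
\[
L(y,\pi_tz)\ge v+w_t-C_1\quad\text{for all }t,\qquad
\frac1D\sum_tw_t\ge\zeta\,\hi+(1-\zeta)\,\lo .
\]
\end{lemma}

\begin{proof}
Define $L_-$ by $2^{-L_-(y)}=\sum_w2^{-L(y,w)}$. Fix $y$. Then $L(y,\cdot)-L_-(y)$ is a code on $\F_2^m$. Put $\ell_t(z)=L(y,\pi_tz)-L_-(y)$. Since $U_t$ is a bijection, $\ell_t+\ell_{\bar t}$ and $\ell_t+m$ are codes on $\F_2^{2m}$.

We need one more code. Order $\F_2^{2m}$ by increasing value of $\max_t\ell_t(z)$. If $z$ is in position $i\ge1$, put
\[\lambda_0(z)=\log i+c\,\Delta(\log i)+\log(1+2/c).\]
This is a code, because
\[
\sum_{i=1}^{4^m}\frac{2^{-c\Delta(\log i)}}{i}\le\sum_{i=1}^{4^m}\bigl(i^{-1-c}+4^{-mc}i^{c-1}\bigr)\le1+2/c .
\]
Let $\psi(s)=s/2+c\Delta(s)$. This function is increasing and $1$-Lipschitz on $\R$. Every image, under one of the maps $\pi_t$, of the first $i$ points has size at most $2^{\max_t\ell_t(z)}$. So Lemma~\ref{lem:set} gives
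\[
\psi(\lambda_0(z))\le\tfrac12\log i+2c\Delta(\log i)+O(1)\le\max_t\ell_t(z)+O(1).
\]
Let $\lambda$ be the merge of $\lambda_0$ and all the codes $\ell_t+\ell_{\bar t}$ and $\ell_t+m$. For an absolute $C_1\ge0$ and all $t$,
\begin{equation}\label{eq:lambda}
\lambda\le\ell_t+m+C_1,\qquad\lambda\le\ell_t+\ell_{\bar t}+C_1,\qquad\psi(\lambda)\le\max_{t'}\ell_{t'}+C_1 .
\end{equation}
Doing this for every $y$ defines a code $L_+(y,z)=L_-(y)+\lambda(z)$.

Now assume the hypotheses, and let $e=L_-(y)-v\ge0$. Then $\lambda(z)\ge s-e$. Put
\[b_t=L(y,\pi_tz)-v+C_1=\ell_t(z)+e+C_1 .\]
From $\ell_t\ge0$, \eqref{eq:lambda} and $\psi(s-e)+e\ge\psi(s)$, we get
\[
b_t\ge\lo,\qquad b_t+b_{\bar t}\ge s,\qquad\max_tb_t\ge\psi(s).
\]
Let $w_t=\min\{b_t,\hi\}$. Since $\lo+\hi=s$ and $\psi(s)\le\hi$, the same three inequalities hold for the $w_t$.

It remains to bound the mean. Call $w_t-s/2$ the \emph{excess} of the map $\pi_t$; it depends only on the map and not on the index. Let $\Sigma=\sum_t(w_t-s/2)$. The two excesses in each pair of \eqref{eq:pairs} have a nonnegative sum, so each such sum lies in $[0,\Sigma]$.

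Any two of the maps $z_1$, $z_2$, $z_1+z_2$ form a pair, because $T_1=I$. Adding two of these pair sums and subtracting the third shows that each of these three maps has excess at least $-\Sigma/2$. Every map in the list is paired with one of them, so every excess is at most $3\Sigma/2$. The largest excess is at least $c\Delta(s)$. Hence $\Sigma\ge c\Delta(s)/2$. Since $\hi-\lo=\Delta(s)$, we may take $\zeta=\frac12+\frac{c}{2D}$.
\end{proof}

\subsection{Schedules}

Fix a positive integer $R$. For $u\in\F_2^{2R}$, let $u_{\le p}$ denote its first $p$ coordinates, and use the same notation for sets. A \emph{grid} is a subset of $\{0,\dots,2R\}$ that contains $0$ and $2R$. A \emph{profile} on a grid is a real function $v$ on it with
\[
v(0)=0,\qquad v(2R)=R,\qquad0\le v(p')-v(p)\le p'-p\quad\text{for }p<p'.
\]
Informally, $v(p)$ is a lower bound on the entropy in the first $p$ coordinates.

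A \emph{schedule of width $B$} starts from the grid $\{0,2R\}$ and is a sequence of steps of two kinds.
\begin{itemize}
\item A \emph{regridding} replaces the current grid $\cG$ by a grid $\cG'$ that has at most $B$ points strictly between any two consecutive points of $\cG$. Points may also be deleted.
\item A \emph{mixing step} keeps the grid. It specifies triples $p-m,p,p+m$ of consecutive grid points whose coordinate blocks $(p-m,p+m]$ are disjoint. Here $m$ may depend on the triple, and $p$ is called its \emph{centre}. For $1\le t\le D$, let $\widehat U_t$ apply $U_t$ to each of these blocks and fix the other coordinates. The same $t$ is used in all blocks.
\end{itemize}

A schedule defines a rooted tree with an invertible matrix $A_\omega$ at each node $\omega$. The root has the identity. At a regridding, a node has one child, with the same matrix. At a mixing step it has $D$ children $\omega t$, with $A_{\omega t}=\widehat U_tA_\omega$.

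A \emph{labelling} assigns to each node $\omega$ a profile $v_\omega$ on its grid. It is \emph{legal} if it obeys the following rules, in which $v$ is the profile of the parent.
\begin{itemize}
\item At a regridding, retained points keep their values. A new point $p$ between consecutive old points $p_-<p_+$ gets the value $\max\{v(p_-),\,v(p_+)-(p_+-p)\}$.
\item At a mixing step, only the values at centres change. For a centre $p$, let
\[
\lo=\max\{v(p-m),\,v(p+m)-m\},\qquad\hi=\min\{v(p+m),\,v(p-m)+m\}.
\]
The $D$ new values at $p$ lie in $[\lo,\hi]$, and their mean is at least $\zeta\,\hi+(1-\zeta)\,\lo$.
\end{itemize}
Both rules turn profiles into profiles.

\begin{proposition}\label{prop:transfer}
For each $B$ there is a constant $C_2$ with the following property. For every schedule of width $B$ with $\tau$ steps, and every $S\subseteq\F_2^{2R}$ with $|S|\ge2^R$, there is a legal labelling such that
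\[\log|(A_\omega S)_{\le p}|\ge v_\omega(p)-C_2\tau-1\]
for every leaf $\omega$ and every point $p$ of the final grid.
\end{proposition}

\begin{proof}
We construct codes from the leaves up, and then profiles from the root down.

\emph{Codes.} For each node $\omega$ and each point $p$ of its grid we define a code $L_{\omega,p}$ on $\F_2^p$. At a leaf it equals $1+\log|(A_\omega S)_{\le p}|$ on $(A_\omega S)_{\le p}$ and $p+1$ elsewhere. At an internal node, the children send codes to its grid points as described next, and $L_{\omega,p}$ is the merge of the codes sent to $p$ together with the constant code $p$.

Consider a regridding with child $\omega'$. For a retained point $p$, send $L_{\omega',p}$ to $p$. For a new point $p$ between consecutive old points $p_-<p_+$, send
\[
y\mapsto-\log\sum_w2^{-L_{\omega',p}(y,w)}\quad\text{to }p_-,\qquad
y\mapsto L_{\omega',p}(y_{\le p})+p_+-p\quad\text{to }p_+ .
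\]
Both are codes, and the first is at most $L_{\omega',p}(y,w)$ for every $w$.

Consider a mixing step. If a grid point $p$ is not a centre, then $\widehat U_t$ induces a bijection $\widehat U_t^{(p)}$ of the first $p$ coordinates. Send the $D$ codes $L_{\omega t,p}\circ\widehat U_t^{(p)}$ to $p$. If $p$ is the centre of a triple, let $L$ be the merge over $t$ of the codes
\[(y,w)\mapsto L_{\omega t,p}\bigl(\widehat U_t^{(p-m)}y,\,w\bigr)\qquad\text{on }\F_2^{p-m}\times\F_2^m.\]
Apply Lemma~\ref{lem:local} to $L$. Send $L_-$ to $p-m$ and $L_+$ to $p+m$.

Each $L_{\omega,p}$ is a merge of at most $2B+D+3$ codes. Put $C_3=\log(2B+D+3)$ and $C_2=C_3+C_1+\log D$.

\emph{Profiles.} Since $|S|\ge2^R$, there is $u\in S$ with $L_{\mathrm{root},2R}(u)\ge R$. Fix this $u$. We construct a legal labelling such that, at every node $\omega$ of depth $j$ and every point $p$ of its grid,
\begin{equation}\label{eq:cert}
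L_{\omega,p}\bigl((A_\omega u)_{\le p}\bigr)\ge v_\omega(p)-C_2j .
\end{equation}
This holds at the root. Suppose it holds at $\omega$. Then every code sent to $p$ has value at least $v_\omega(p)-C_2j-C_3$ at $(A_\omega u)_{\le p}$. This gives \eqref{eq:cert} for the children at retained points and at non-centres. At a new point of a regridding, the two codes that were sent give the two terms of the prescribed maximum.

At a centre $p$, write $(A_\omega u)_{\le p+m}=(y,z)$ with $y\in\F_2^{p-m}$. The hypotheses of Lemma~\ref{lem:local} hold with
\[v=v_\omega(p-m)-C_2j-C_3,\qquad s=v_\omega(p+m)-v_\omega(p-m).\]
Set $v_{\omega t}(p)=v_\omega(p-m)+w_t$. These values obey the mixing rule. Since $(A_{\omega t}u)_{\le p}=(\widehat U_t^{(p-m)}y,\pi_tz)$, we have
\[
L_{\omega t,p}\bigl((A_{\omega t}u)_{\le p}\bigr)\ge L(y,\pi_tz)-\log D\ge v_{\omega t}(p)-C_2(j+1).
\]
This completes the induction. At a leaf, the left side of \eqref{eq:cert} is $1+\log|(A_\omega S)_{\le p}|$.
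\end{proof}

\section{A schedule of logarithmic length}\label{sec:schedule}

We now give a schedule with $O(\log R)$ steps in which every legal labelling has a leaf with $v(p)\ge R-O(1)$ for some $p\le R$. Throughout, fix a legal labelling. Expectations refer to a walk down the tree from a given node that chooses children uniformly at random.

Put
\[\rho=\frac{1-\zeta}{\zeta}<1,\qquad\theta=2\sqrt{\zeta(1-\zeta)}<1.\]
Choose a power of two $b\ge2$ with $\rho^{b/4}\le1/400$. Then choose an integer $J$ with $\theta^J\rho^{-5b}\le1/400$. These are absolute constants.

\subsection{Approximately sorting one window}

A \emph{window} is a run of consecutive grid points $p,p+m,\dots,p+Fm$ with $2\le F\le3b$. Its \emph{height} is $s=v(p+Fm)-v(p)$. A \emph{sweep} consists of two mixing steps. The centres in the first are the interior points $p+jm$ with $j$ odd, and in the second those with $j$ even. The values at the two ends do not change. Windows with disjoint interiors can be swept simultaneously.

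\begin{lemma}\label{lem:window}
Start at any node and perform $J$ sweeps. For every $0\le j\le F$ with $|jm-s|\ge bm/4$, the resulting profile $v'$ satisfies
\[
\E\,v'(p+jm)\ge v(p)+\min\{jm,s\}-\frac{\min\{s,Fm-s\}}{200}.
\]
\end{lemma}

\begin{proof}
Rescale by writing $v_j=(v(p+jm)-v(p))/m$ and replacing $s$ by $s/m$. Then $v_0=0$ and $v_F=s$ throughout. Put
\[a_j=\min\{j,s\},\qquad\delta=\min\{s,F-s\},\qquad\Lambda=\ln(1/\rho).\]

When $v_j$ is updated, $(\lo,\hi)$ is either $(v_{j-1},v_{j+1})$ or $(v_{j+1}-1,v_{j-1}+1)$. The function $y\mapsto\rho^y$ is convex and decreasing. Bounding it by its chord, and using $\zeta\rho=1-\zeta$ in the second case, we get
\begin{equation}\label{eq:linear}
\E\,\rho^{v_j^{\rm new}}\le\zeta\rho^{\hi}+(1-\zeta)\rho^{\lo}=\zeta\rho^{v_{j+1}}+(1-\zeta)\rho^{v_{j-1}},
\end{equation}
conditionally on the current node.

The sequences $1$ and $\rho^j$ satisfy $u_j=\zeta u_{j+1}+(1-\zeta)u_{j-1}$. Hence so does
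\[u_j=\frac{\rho^j+\rho^s-\rho^{j+s}-\rho^F}{1-\rho^F},\]
which has $u_0=1$ and $u_F=\rho^s$. Direct calculation gives
\[
\rho^{-a_j}u_j-1=\rho^{|j-s|}\,\frac{(1-\rho^{a_j})(1-\rho^{F-\max\{j,s\}})}{1-\rho^F}.
\]
Both factors in the numerator lie in $[0,1-\rho^F]$. The first is at most $\Lambda s$ and the second is at most $\Lambda(F-s)$. Therefore
\begin{equation}\label{eq:stationary}
0\le\rho^{-a_j}u_j-1\le\rho^{|j-s|}\Lambda\delta .
\end{equation}

Let $e_j=\E\rho^{v_j}-u_j$ at the current time. Always $e_0=e_F=0$. Every profile has $\max\{0,s-F+j\}\le v_j\le a_j$, so $0\le a_j-v_j\le\delta$. Hence initially
\[
e_j\le\rho^{v_j}-\rho^{a_j}\le\Lambda\delta\le\Lambda\delta\,\phi_j,\qquad\text{where }\phi_j=\rho^{(j-F)/2}.
\]
By \eqref{eq:linear}, an update replaces $e_j$ by at most $\zeta e_{j+1}+(1-\zeta)e_{j-1}$. Also $\zeta\phi_{j+1}+(1-\zeta)\phi_{j-1}=\theta\phi_j$. A sweep updates every interior point. So after $J$ sweeps, $e_j\le\theta^J\Lambda\delta\phi_j$ for all $j$.

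Finally, $\Lambda y\le\rho^{-y}-1$ for all real $y$. With \eqref{eq:stationary}, this gives
\[
\Lambda\,\E(a_j-v_j)\le\rho^{-a_j}(u_j+e_j)-1\le\bigl(\rho^{|j-s|}+\theta^J\rho^{-3F/2}\bigr)\Lambda\delta\le\frac{\Lambda\delta}{200}.\qedhere
\]
\end{proof}

\subsection{Rounds}

Let $R=2^\ell\ge4b$. In this subsection positions are measured from the midpoint, so $q$ stands for the point $R+q$. For a profile $v$ put
\[\gap(q)=\min\{R+q,R\}-v(R+q).\]
This is nonnegative and vanishes at $q=\pm R$. For $0\le i\le\ell$ define the grid
\[\cG_i=\{\pm R\}\cup\{\pm2^j:\ j=i,i+2,i+4,\dots,\ \ j\le\ell\}.\]
For a profile on $\cG_i$ put
\[
G_j=\gap(2^j)+\gap(-2^j),\qquad\Phi_i=\sum_{t\ge0}4^tG_{i+2t},
\]
where $G_j=0$ for $j\ge\ell$.

For $b\le2^i\le R$, \emph{round $i$} leads from $\cG_i$ to $\cG_{i-1}$ as follows.
\begin{enumerate}
\item Regrid to create windows. Divide $[-2^i,2^i]$ into $2b$ equal parts. For $j=i,i+2,\dots$ with $j+2\le\ell$, divide each of $[2^j,2^{j+2}]$ and $[-2^{j+2},-2^j]$ into $3b$ equal parts.
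\item Perform $J$ sweeps in all these windows simultaneously.
\item Regrid to $\cG_{i-1}$. This only deletes points.
\end{enumerate}

\begin{lemma}\label{lem:round}
If $\Phi_i\le2^i/4$ at a node where round $i$ begins, then some descendant at the end of the round has $\Phi_{i-1}\le\Phi_i+2^i/64$.
\end{lemma}

\begin{proof}
Every gap on $\cG_i$ is at most $2^i/4$. The table lists the windows, their heights, and the points of $\cG_{i-1}$ inside them, which we call targets. The offset of a target is its distance from the left end of its window.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|c|c|c}
\text{window}&\text{height}&\text{target}&\text{offset}\\\hline
{[2^j,2^{j+2}]}&\gap(2^j)-\gap(2^{j+2})\le\frac14\cdot2^j&2^{j+1}&2^j\\
{[-2^{j+2},-2^j]}&3\cdot2^j-\gap(-2^j)+\gap(-2^{j+2})\ge\frac{11}4\cdot2^j&-2^{j+1}&2\cdot2^j\\
{[-2^i,2^i]}&2^i+\gap(-2^i)-\gap(2^i)\in[\frac34\cdot2^i,\frac54\cdot2^i]&\pm2^{i-1}&2^i\pm2^{i-1}
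\end{array}
\]
The spacing $m$ is $2^j/b$ in the first two rows and $2^i/b$ in the third. In every case the offset and the height differ by at least $bm/4$, so Lemma~\ref{lem:window} applies.

For a positive target the offset exceeds the height. The main term of Lemma~\ref{lem:window} is then the value of $v$ at the right end of the window. For a negative target the offset is less than the height, and the main term is the value at the left end plus the offset. In both cases the main term corresponds to the same gap as at that end of the window.

The error term of the lemma is at most $\gap(2^j)/200$, $\gap(-2^j)/200$ and $2^i/200$ in the three rows. Using primes for the end of the round, we get
\[
\E G'_{i-1}\le G_i+\frac{2\cdot2^i}{200},\qquad\E G'_{j+1}\le G_{j+2}+\frac{G_j}{200}\quad(j=i,i+2,\dots).
\]
The second inequality also holds when $j+2>\ell$, since then $G'_{j+1}=0$. Summing with weights $4^t$ gives
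\[
\E\,\Phi'_{i-1}\le\Bigl(1+\frac4{200}\Bigr)\Phi_i+\frac{2\cdot2^i}{200}\le\Phi_i+\frac{3\cdot2^i}{200}\le\Phi_i+\frac{2^i}{64}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:hash}}

\emph{Phase $i$} consists of rounds $i$, $i-1$ and $i-2$, followed by a regridding from $\cG_{i-3}$ to $\cG_{i-1}$. This regridding deletes the two innermost points. Our schedule runs phases $i=\ell,\ell-1,\dots,\log(4b)$. It starts from $\cG_\ell$, which consists of the two endpoints. It has width $3b$ and $\tau=O(\log R)$ steps.

We claim that every legal labelling has a path on which $\Phi_i\le2^i/32$ at the start of each phase $i$, and also at the end of the schedule, where $2^i=2b$. Initially $\Phi_\ell=0$. Suppose that $\Phi_i\le\frac8{256}\cdot2^i$ at the start of phase $i$. Three applications of Lemma~\ref{lem:round} lead to nodes with
\[
\Phi_{i-1}\le\tfrac{12}{256}\cdot2^i,\qquad\Phi_{i-2}\le\tfrac{14}{256}\cdot2^i,\qquad\Phi_{i-3}\le\tfrac{15}{256}\cdot2^i.
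\]
The hypothesis of the lemma holds each time, because all these bounds are below $2^{i-2}/4$. At the last of these nodes, $\Phi_{i-3}=G_{i-3}+4\Phi_{i-1}$. So after the regridding, $\Phi_{i-1}\le2^i/64=2^{i-1}/32$. This proves the claim.

At the leaf of this path $\gap(-2b)\le b$, so $v(R-2b)\ge R-3b$. For each leaf $\omega$ define the linear map $g_\omega(u)=(A_\omega u)_{\le R}$. By Proposition~\ref{prop:transfer}, every $S\subseteq\F_2^{2R}$ with $|S|\ge2^R$ has a leaf $\omega$ with
\begin{equation}\label{eq:balanced}
|g_\omega(S)|\ge|(A_\omega S)_{\le R-2b}|\ge2^{R-3b-C_2\tau-1}\ge2^R/R^{O(1)} .
\end{equation}
There are at most $D^\tau=R^{O(1)}$ leaves. The maps $g_\omega$ do not depend on $S$, and they can all be computed in time $R^{O(1)}$. The codes and labellings are used only in the analysis.

Now let $0\le r\le n$ be arbitrary. Let $R$ be the least power of two that is at least $\max\{n,4b\}$. Inside $\F_2^{2R}$, place $\F_2^n$ and a subspace $V$ of dimension $R-r$ on disjoint sets of coordinates. For each leaf $\omega$ we have $\dim g_\omega(V)\le R-r$. So we can compute a linear surjection $\varphi_\omega:\F_2^R\to\F_2^r$ that vanishes on $g_\omega(V)$. Let $h_\omega$ be the restriction of $\varphi_\omega g_\omega$ to $\F_2^n$, and let $\cH_r$ consist of these maps.

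If $S\subseteq\F_2^n$ has $|S|\ge2^r$, then $|S+V|\ge2^R$. Choose $\omega$ as in \eqref{eq:balanced} for the set $S+V$. The fibres of $\varphi_\omega$ have size $2^{R-r}$, so
\[
|h_\omega(S)|=\bigl|\varphi_\omega\bigl(g_\omega(S+V)\bigr)\bigr|\ge2^{r-R}\,|g_\omega(S+V)|\ge2^r/R^{O(1)} .
\]
Since $R=O(n)$ and $n\ge2$, this proves Theorem~\ref{thm:hash}, and with it Theorem~\ref{thm:main} and Corollary~\ref{cor:section}. \qed

\end{document}
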